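\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\K}{\mathcal K}
\newcommand{\Kn}{\mathcal K^{\mathrm n}}
\newcommand{\Kf}{\mathcal K^{\mathrm f}}
\newcommand{\pn}{\phi^{\mathrm n}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\Large\bfseries Derivation of the Vlasov--Poisson--Boltzmann equation without angular cutoff from Riesz particles with vanishing velocity noise}
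\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ particles on $\T^3$ with an unregularized repulsive potential $|x|^{-s}$, $s>4$, in the Boltzmann--Grad scaling. An unregularized mean-field Coulomb potential of either sign may be added. The velocities are driven by independent Brownian motions of intensity $\sigma\in[N^{-\eta},1]$. We prove that the $k$-particle marginals lie within $CkN^{-\eta}$, in total variation, of the tensor powers of the solution of the Vlasov--Poisson--Boltzmann--Fokker--Planck equation without angular cutoff. The estimate holds on any finite interval on which that solution is regular, and $\eta>0$ depends only on $s$. Letting the noise vanish, we obtain the non-cutoff Boltzmann and Vlasov--Poisson--Boltzmann equations for all hard inverse power laws. The proof replaces the BBGKY hierarchy by a bound on the marginals that is renewed, without accumulated loss, each time a finite group of particles travels freely for a short time.
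\end{abstract}

\section{Introduction}

Jiang and Wu \cite{JW} proved propagation of chaos on arbitrary finite intervals for Langevin particles with potential $|x|^{-s}$, $s<3/2$ in three dimensions. Their argument needs an integrable force, and the limit is collisionless. We study the same kind of system with a non-integrable Riesz force, scaled so that close encounters survive in the limit. Theorem~\ref{thm:main} identifies the limit and gives a rate. Theorem~\ref{thm:vanishing} removes the noise from the limiting equation.

\subsection{The models}

Let $\T^3=(\R/\mathbb Z)^3$, $s>4$, $\kappa\in\R$ and $\varepsilon=N^{-1/2}$. For $a\in\{1,s\}$, let $\phi_a$ be even on $\T^3$ and smooth off the origin, with $\phi_a-|x|^{-a}$ smooth near the origin. The periodic Coulomb potential is an admissible $\phi_1$. The particles $Z_i=(X_i,V_i)$ solve
\begin{equation}\label{eq:particles}
\dd X_i=V_i\dd t,\qquad
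\dd V_i=\sum_{j\ne i}\K(X_i-X_j)\dd t+\sqrt{2\sigma}\dd B_i,\qquad
\K=-\nabla\Big(\varepsilon^s\phi_s+\frac\kappa N\phi_1\Big),
\end{equation}
with independent Brownian motions $B_i$. The pair potential is bounded below and tends to $+\infty$ at the origin. The system therefore has a unique global strong solution \cite[Proposition~5.1]{JW}. The initial law is the usual one for the Boltzmann--Grad limit:
\begin{equation}\label{eq:data}
F_N(0)=\mathcal Z_N^{-1}\ind_{\{\min_{i\ne j}|x_i-x_j|\ge\varepsilon\}}f_0^{\otimes N}.
\end{equation}

Consider two particles in $\R^3$ with potential $|y|^{-s}$, incoming velocities $v,v_*$, and impact parameter $b\perp v-v_*$. Let $v'$ be the outgoing velocity of the first one. The Boltzmann operator is defined by
\[
\int Q(g,h)\varphi\dd v=\iiint |v-v_*|\,g(v_*)h(v)\,[\varphi(v')-\varphi(v)]\dd b\dd v_*\dd v .
\]
All impact parameters are included, so there is no angular cutoff. The collision kernel is homogeneous of degree $1-4/s$ in $v-v_*$. Thus $s>4$ is exactly the range of hard potentials. The limiting equation is
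\begin{equation}\label{eq:limit}
\partial_tf+v\cdot\nabla_xf+E_f\cdot\nabla_vf=Q(f,f)+\sigma\Delta_vf,\qquad
E_f=-\kappa\nabla\phi_1*\int f\dd v .
\end{equation}
For $\sigma=0$ it is the Vlasov--Poisson--Boltzmann equation. For $\sigma=\kappa=0$ it is the Boltzmann equation.

\paragraph{Notation.}
We write $z=(x,v)$, $X_{ij}=X_i-X_j$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. The $k$-particle marginal is $F_{N,k}(t)$, the empirical measure is $\mu_t$, and the filtration is $\mathcal F_t$. Let $P_t$ be the semigroup of $\partial_t+v\cdot\nabla_x-\sigma\Delta_v$, with kernel $p_t(z',z)$ from $z'$ to $z$. For bounded $t$, its Gaussian form gives
\begin{equation}\label{eq:kernel}
p_t\le C\sigma^{-3}t^{-6},\qquad
|\nabla_{v'}p_t|\le C\sigma^{-7/2}t^{-13/2},\qquad
\|\nabla_{v'}p_t\|_{L^1}\le C(\sigma t)^{-1/2},
\end{equation}
the last norm being taken in either variable. With $\omega(v)=\langle v\rangle^{-6}$ we also have $P_t\omega\le C\omega$.

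\subsection{Main results}

\begin{assumption}[Limiting solution]\label{ass}
Equation \eqref{eq:limit} has a continuous distributional solution $f\ge0$ on $[0,T]$, with unit mass and $f(0)=f_0$, such that
\[
f+|\nabla_vf|\le C_0e^{-a_0|v|^2}\qquad\text{for some }a_0,C_0>0 .
\]
\end{assumption}

\begin{theorem}\label{thm:main}
For every $s>4$ there is $\eta=\eta(s)>0$ with the following property. Let $N^{-\eta}\le\sigma\le1$, and let Assumption~\ref{ass} hold for this $\sigma$. Then the solution of \eqref{eq:particles}--\eqref{eq:data} satisfies
\[
\sup_{0\le t\le T}\|F_{N,k}(t)-f(t)^{\otimes k}\|_{\TV}\le CkN^{-\eta},\qquad1\le k\le N .
\]
The constant $C$ depends only on $s,\kappa,T,a_0,C_0$ and the potentials. In particular, it is independent of $\sigma$.
\end{theorem}

Neither $T$ nor the data need be small. For analytic data, Assumption~\ref{ass} holds uniformly in $\sigma$ on some time interval, and we obtain an unconditional statement.

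\begin{theorem}[Vanishing noise]\label{thm:vanishing}
Let $s>4$. Suppose that, for some $a>0$, the probability density $f_0$ extends holomorphically to $|\operatorname{Im}x|,|\operatorname{Im}v|<a$, with $|f_0|\le Ce^{-a|\operatorname{Re}v|^2}$. Then there are $T>0$ and a classical solution $f$ of \eqref{eq:limit} with $\sigma=0$ on $[0,T]$ such that the following holds. If the noise in \eqref{eq:particles} satisfies $N^{-\eta}\le\sigma_N\to0$, then for every $k$,
\[
\sup_{0\le t\le T}\|F_{N,k}(t)-f(t)^{\otimes k}\|_{\TV}\longrightarrow0 .
\]
\end{theorem}

\begin{remark}
During a collision, the noise changes the velocities by about $\sqrt{\sigma\varepsilon}$. The collision kernel is therefore produced by the Hamiltonian forces alone. The proof does need noise between collisions, and we do not treat \eqref{eq:particles} with $\sigma=0$. Nor do we treat $2\le s\le4$, or the deterministic Coulomb mean-field limit.
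\end{remark}

\paragraph{Relation to previous work.}
For singular mean-field forces with velocity noise, Bresch, Jabin and Soler \cite{BJS} controlled the BBGKY hierarchy in weighted $L^q$ spaces. The three-dimensional Coulomb force was reached for short times in \cite{FW,JW0}, and for all finite times in \cite{JW}. The duality method of \cite{BDJ} has been extended to the deterministic planar Coulomb system \cite{DJ}. Nam and Nguyen \cite{NN} extended it, with vanishing noise, to all sub-Coulomb forces in three dimensions. In all these works the force is locally integrable and the limit has no collision term.

Lanford \cite{La} derived the Boltzmann equation from hard spheres for short times. Finite-range potentials were treated in \cite{Ki,GST,PSS}. Deng, Hani and Ma \cite{DHM} covered, for hard spheres, the whole lifespan of a regular solution. These theorems need no noise, but the interaction has finite range. For infinite range, Ayi \cite{Ay} obtained the linear non-cutoff equation for very rapidly decaying potentials; see also \cite{DP} for a Lorentz gas. In the stochastic models of \cite{Re,FM}, the collision law is prescribed rather than generated by forces. To our knowledge, the nonlinear inhomogeneous equation without cutoff had not been derived from an inverse power force, with or without noise.

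Several ideas are borrowed. Adding a weak noise that disappears in the limit goes back to Olla, Varadhan and Yau \cite{OVY}. From \cite{BJS,JW} we take the use of velocity diffusion to absorb the derivative in the interaction term. From \cite{JW} we also take the splitting of the force, with a bound on the far part that is imposed first and verified afterwards. Backward clusters are a standard tool \cite{APST}. The $L^1$ stability argument follows \cite{DM,Li}. The new ingredient is the marginal bound of Section~\ref{sec:aux}.

\paragraph{Proof strategy.}
We stop the system at the first time $T^*$ at which a mesoscopic density, an energy, a local particle number or a collision cluster becomes too large.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{Marginal bounds.} Before $T^*$, any fixed number of particles, together with their recent collision partners, share a recent time window without close encounters. The noise turns the mesoscopic density bound into a pointwise bound at the end of that window. Liouville's theorem carries this bound through the later collisions.
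\item \emph{The collision flux.} Most encounters involve two particles that have just had such a window. The microscopic force flux is therefore close to that of \eqref{eq:limit}.
\item \emph{Stability.} An $L^1$ estimate, whose growth rate does not involve $\sigma$, compares the smoothed empirical measure with $f$.
\item \emph{Removal of the stopping.} The preceding estimates improve every condition that defines $T^*$.
\end{enumerate}
Section~\ref{sec:stop} defines $T^*$, and Section~\ref{sec:aux} proves (i). Section~\ref{sec:chaos} proves (ii)--(iv), using the scattering estimates of Section~\ref{sec:two}. Appendix~\ref{app} proves Theorem~\ref{thm:vanishing}.

\section{Conditioning and the stopping time}\label{sec:stop}

Put $c_0=\frac12(\frac16-\frac1{s+2})$, which is positive because $s>4$. Set
\[
R=N^{\frac1{2s+4}},\quad r=R\varepsilon,\quad \tau'=N^{-1/6},\quad\tau=N^{c_0}\tau',\quad\Lambda=N^\eta,\quad L=\Lambda^2 .
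\]
Then
\begin{equation}\label{eq:scales}
Nr^2\tau=R^2\tau=N^{-c_0},\qquad N\tau^6=N^{6c_0},\qquad\varepsilon^sr^{-s-1}=R,\qquad r\le N^{-5/12}.
\end{equation}

We write $A\lesssim B$ if $A\le C\Lambda^aB$. The exponents $a$ and $c>0$ may change from line to line, but they depend only on $s$. The constant $C$ may also depend on the data in Theorem~\ref{thm:main} and on fixed integers, such as orders of moments. We take $\eta$ so small that the finitely many factors $\Lambda^a$ are absorbed by the factors $N^{-c}$. Orders of moments are chosen after $\eta$, and $N$ is large. A quantity is \emph{negligible} if it is $O(N^{-q})$ for all $q$. Negligible additive errors are omitted from the estimates.

Integrating out one particle in \eqref{eq:data}, at fixed $\varepsilon$, gives $\mathcal Z_{n+1}\ge(1-Cn\varepsilon^3)\mathcal Z_n$. Since $N\varepsilon^3=\varepsilon$, we obtain
\begin{equation}\label{eq:initial}
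F_{N,k}(0)\le(1-C\varepsilon)^{-k}f_0^{\otimes k},\qquad
\|F_{N,k}(0)-f_0^{\otimes k}\|_{\TV}\le Ck\varepsilon,\qquad
\E\|\mu_0-f_0\|_{H^{-4}}^2\le C\varepsilon .
\end{equation}

Fix a smooth nonincreasing $\chi$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Define the near potential, the near and far forces, and the energies by
\[
\pn(x)=\varepsilon^s|x|^{-s}\chi(|x|/r),\quad\Kn=-\nabla\pn,\quad\Kf=\K-\Kn,\quad
e_i=1+|V_i|^2+\sum_{j\ne i}\pn(X_{ij}).
\]
The initial separation implies $e_i(0)\le C\langle V_i(0)\rangle^2$.

The \emph{windows} are the intervals $I_n=[n\tau,(n+1)\tau]$. Two particles are \emph{linked} when their distance is at most $r$. Let $t\in(n\tau,(n+1)\tau]$, or $t=n=0$, and truncate $I_n$ at $t$. The \emph{backward cluster} of a set $S$ at time $t$ is defined as follows. Put $S_{n+1}=S$. For $m\le n$, let $S_m$ consist of $S_{m+1}$ and all particles joined to it by a chain of links occurring in $I_m$. The window $I_m$ is \emph{busy} if some member of $S_m$ has a link in it. The cluster of a union is the union of the clusters.

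Let $n_1,n_2$ be the integers, depending only on $s$, chosen in Lemma~\ref{lem:clusters}. Let $k_0$ be a fixed integer larger than all particle numbers used in the moment estimates. Put $M=(k_0+n_1)n_2+3$. Let $T^*$ be the minimum of $T$ and the infimum of the times $t$ at which one of the following conditions fails.
\begin{enumerate}[label=(S\arabic*)]
\item If $t=n\tau$, then $\varrho_{n+1}:=P_\tau\mu_{n\tau}\le\Lambda\omega$.
\item $e_i(t)<L^2$ for all $i$.
\item Every ball of radius $N^{-1/3}$ contains at most $\Lambda^8$ particles.
\item Over the last $M+1$ windows, the backward cluster of each particle has at most $n_1$ members and at most $n_2$ busy windows.
\end{enumerate}

Before $T^*$, speeds are at most $L$ and distances are at least $\varepsilon/L$. On $\{|x|\ge\varepsilon/(4L)\}$ we have $|\K|\lesssim N^{1/2}$ and $N\int|\K|\lesssim1$. Summing over dyadic shells with (S3) and \eqref{eq:scales} gives
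\begin{equation}\label{eq:far}
\sum_{j\ne i}|\Kf(X_{ij})|\lesssim R,\qquad t<T^* .
\end{equation}
With $G_i=\sum_{j\ne i}\Kf(X_{ij})$, It\^o's formula reads
\begin{equation}\label{eq:energy}
\dd e_i=\sum_{j\ne i}\Kn(X_{ij})\cdot(V_i+V_j)\dd t+2V_i\cdot G_i\dd t+6\sigma\dd t+2\sqrt{2\sigma}\,V_i\cdot\dd B_i .
\end{equation}
The summand in the first term is antisymmetric in $i,j$. Outside a negligible event, the other terms contribute at most $1$ on any part of a window before $T^*$. Hence a bounded group with no outside links changes its total energy by at most $C$ per window.

We use one elementary device for moments. Let $Y=\sum_\alpha Y_\alpha$, where $Y_\alpha\ge0$ is attached to a set $\alpha$ of particles. Suppose that, for each $\alpha$, the terms whose sets meet $\alpha$ sum to at most $Y^*$. Then
\begin{equation}\label{eq:moment}
(Y-kY^*)_+^k\le\sum_{\alpha_1,\dots,\alpha_k\ \mathrm{disjoint}}Y_{\alpha_1}\cdots Y_{\alpha_k}.
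\end{equation}

\section{Auxiliary dynamics and marginal estimates}\label{sec:aux}

In the \emph{auxiliary dynamics}, a bounded number of particles start at a common time, and each is removed at a prescribed exit time. Those present interact through $\Kn$ only and are driven by their own noises. The duration is at most $2M+3$ windows. We write $\E^0$ for expectation over the noises. For a fixed noise path, the map from initial states to exit states preserves Lebesgue measure on its domain. The dynamics is covariant under translations and Galilean boosts.

\subsection{Three lemmas on finite groups}

Set $\widetilde B_i(t)=B_i(t)+(2\sigma)^{-1/2}\int_0^{t\wedge T^*}G_i$. Before $T^*$, a group with no outside links follows the auxiliary dynamics driven by the $\widetilde B_i$.

\begin{lemma}\label{lem:girsanov}
Let $\Psi$ be a function of $\mathcal F_t$ and of the increments of boundedly many $\widetilde B_i$ over boundedly many windows after $t$, with $|\Psi|\le N^C$. Then
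\[
|\E[\Psi\mid\mathcal F_t]-\E^0\Psi|\le N^{-c}\,\E^0|\Psi|,
\]
where under $\E^0$ the increments are Brownian.
\end{lemma}

\begin{proof}
By \eqref{eq:far}, the exponent of the Girsanov density has quadratic variation $\lesssim R^2\tau=N^{-c_0}$. Under either measure, the exponent is therefore at most $N^{-c_0/4}$ in modulus outside a negligible event.
\end{proof}

\begin{lemma}\label{lem:volume}
Fix the noises and exit times of $n$ auxiliary particles. Let $k\ge1$ of them, the roots, stay until the final time. Let $\mathcal A$ be the set of initial states for which speeds stay below $CL$ and every particle is joined to a root by a chain of links. For $\Psi\ge0$,
\[
\int_{\mathcal A}\Psi(\text{final states of the roots})\dd z_1\cdots\dd z_n\le C(r^2\tau L^4)^{n-k}\|\Psi\|_1 .
\]
The same bound holds with the initial states of the roots. In that version, the speed bound is needed only until the chains are complete.
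\end{lemma}

\begin{proof}
We start with the second version. Place the roots in one group and every other particle in a group of its own. Merge two groups when they first become linked. There are boundedly many possible orders of merging; fix one.

Until two groups $D_1,D_2$ merge, each follows its own auxiliary dynamics. At least one of them, say $D_2$, contains no root. The conditions that describe the earlier mergers within $D_2$ are invariant under a common translation of its initial positions. The new merger confines this translation to the $r$-neighborhood of boundedly many curves of length $CL\tau$. That set has volume at most $Cr^2L\tau$.

Undo the mergers one at a time, starting with the last. Each gives a factor $Cr^2L\tau$, and each remaining non-root particle gives a factor $CL^3$. This proves the bound. For the first version, change variables to the exit states and merge the groups in reversed time.
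\end{proof}

The next lemma rules out persistent recollisions, for arbitrary initial states.

\begin{lemma}\label{lem:dispersal}
Start $n\le n_1$ auxiliary particles at time $0$, without exits, from any state with $\sum e_i\le CL^2$. The probability of a link during $[\tau',2\tau]$ is at most $N^{-1/5}$.
\end{lemma}

\begin{proof}
Outside a negligible event, speeds stay below $CL$. Since $L\tau\to0$, we may work in $\R^3$. Put $h=\tau'/n_1$. We show by induction on $n$ that a link in $[(n-1)h,2\tau]$ has probability $\lesssim r^2\tau'^{-7/2}\le N^{-1/4}$. The case $n=1$ is trivial.

Let bars denote averages over the group, and set
\[
\mathcal E=\tfrac12\sum|v_i-\bar v|^2+\sum_{i<j}\pn(x_i-x_j),\qquad W=\Big(\sum|x_i-\bar x|^2\Big)^{1/2}.
\]
It\^o's formula for $(\mathcal E+\sigma\tau')^{1/2}$ shows that $|\sqrt{\mathcal E}-\sqrt{\mathcal E(0)}|\le\Lambda\sqrt{\tau'}$ on $[0,2\tau']$, outside a negligible event. Put $U=\max\{\sqrt{\mathcal E(0)},\Lambda^2\sqrt{\tau'}\}$ and $D=U\tau'\Lambda^{-4}$. Then $D\gg r$, and relative speeds are at most $CU$ on that interval. Since $-x\cdot\nabla\pn\ge s\pn$, there is a real Brownian motion $\beta$ such that
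\[
\dd\dot W\ge\sqrt{2\sigma}\dd\beta,\qquad\dd(W\dot W)\ge2\mathcal E\dd t+\sqrt{2\sigma}\,W\dd\beta .
\]

We claim that the event $\{W\le D\text{ on }[0,h]\}$ is negligible. Suppose first that $U=\sqrt{\mathcal E(0)}$. Up to a negligible event, the second inequality would give $U^2h\le CDU+\Lambda D\sqrt{\tau'}$, which is false. Otherwise $D=\tau'^{3/2}\Lambda^{-2}$. By the first inequality, a second difference of $W$ with step $\tau'/\Lambda$ dominates a centered Gaussian variable with standard deviation at least $D$. On our event, these differences are at most $2D$. Disjoint intervals in $[0,h]$ give at least $\Lambda/C$ independent such variables. The claim follows.

When $W\ge D$, the group splits into two parts at distance at least $D/C$. They cannot become linked during the next $\tau'\Lambda^{-5}$ units of time. Until they do, they evolve independently. Under the independent evolutions, each center of mass is a Gaussian process independent of the internal motions. Thus, a time $t$ after the split, the separation of two particles from different parts has density at most $C(\sigma t^3)^{-3/2}$. A link forces this separation to stay below $2r$ for a time $r/(CL)$. Its probability is therefore at most
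\[
\frac{CL}r\int_{\tau'\Lambda^{-5}/2}^\infty r^3(\sigma t^3)^{-3/2}\dd t\lesssim r^2\tau'^{-7/2}.
\]
Apply the induction hypothesis to each part.
\end{proof}

\subsection{Bounds on the marginals}

Call a family of $n$ labels with exit times \emph{admissible from $m\tau$} if two conditions hold. While present, its members are linked only to members that are present. Moreover, either $m=0$ or no member has a link in $I_{m-1}$.

For $m\ge1$, condition on $\mathcal F_{(m-1)\tau}$ and apply Lemma~\ref{lem:girsanov}, with no force acting in $I_{m-1}$. Under $\E^0$, the states at time $m\tau$ are independent, with densities $p_\tau(Z_i((m-1)\tau),\cdot)$. The sum of these densities over $i$ is $N\varrho_m\le N\Lambda\omega$. Hence, for every functional $0\le\Psi\le N^C$ of the paths before $T^*$,
\begin{equation}\label{eq:entry}
\E\sum_{\text{admissible labels}}\Psi\le C(N\Lambda)^n\int\E^0\Psi(\text{auxiliary paths from }z_1,\dots,z_n)\prod_{l}\omega(v_l)\dd z_l .
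\end{equation}
For $m=0$, the same bound follows from \eqref{eq:initial}. In \eqref{eq:entry} and Lemma~\ref{lem:volume} together, each non-root particle contributes the factor
\begin{equation}\label{eq:gain}
CN\Lambda r^2\tau L^4\le N^{-c_0/2}.
\end{equation}

\begin{proposition}\label{prop:marginal}
For $k\le k_0$ and $0\le\Psi\le N^C$,
\[
\E\,\ind_{t<T^*}\sum_{i_1,\dots,i_k\ \mathrm{distinct}}\Psi(Z_{i_1}(t),\dots,Z_{i_k}(t))\le C(N\Lambda)^k\|\Psi\|_1 .
\]
\end{proposition}

\begin{proof}
By (S4), the backward cluster of $\{i_1,\dots,i_k\}$ has at most $kn_1$ members and at most $kn_2\le M-3$ busy windows. Choose a complete window $I_{m-1}$ that is not busy, or take $m=0$ if the last $M+1$ windows reach time zero. Let the members of $S_l\setminus S_{l+1}$ exit at $\min\{(l+1)\tau,t\}$. Then $S_m$ is admissible from $m\tau$, and every member is joined to a root. There are boundedly many choices of $m$ and of the exit times. Apply \eqref{eq:entry}, Lemma~\ref{lem:volume} and \eqref{eq:gain}.
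\end{proof}

For $u\in I_n$ with $n\ge1$, call a pair \emph{plain at $u$} if neither particle has a link in $I_{n-1}$ and neither is linked to a third particle in $[n\tau,u]$. Define $\widehat Z_{ij}(u)$ by starting from the true states of $i,j$ at time $(n-1)\tau$ and using the noises $\widetilde B_i,\widetilde B_j$. No force acts in $I_{n-1}$, and only their mutual near force acts in $I_n$. For a plain pair and $u<T^*$, this is the true state. Set
\[
\mathcal D=\{|v_1|,|v_2|\le4L,\ \pn(x_1-x_2)\le16L^2\},\qquad
\mathsf m_q=\sup_{t\le T}\E\sum_ie_i(t\wedge T^*)^q .
\]

\begin{lemma}\label{lem:pairs}
Let $q\ge0$, and let $0\le\lambda\le N^C$ be a function of the relative position. Then
\begin{equation}\label{eq:pairs}
\E\,\ind_{u<T^*}\sum_{i\ne j}e_i(u)^q\lambda(X_{ij}(u))\lesssim N\|\lambda\|_1\mathsf m_q .
\end{equation}
If $u\in I_n$, $n\ge1$ and $u-n\tau\ge\tau'$, the pairs that are not plain contribute at most $N^{1-c}\|\lambda\|_1\mathsf m_q$. Their contribution to $\E\ind_{u<T^*}\sum(\lambda\ind_{\mathcal D})(\widehat Z_{ij}(u))$ is at most $N^{2-c}\|\lambda\|_1$.
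\end{lemma}

\begin{proof}
Use the cluster from the preceding proof with $k=2$, choosing $m\le n-1$ when $n\ge1$. Let $l$ be its member with the largest energy at time $m\tau$. By \eqref{eq:energy}, $e_i(u)\le C\langle V_l(m\tau)\rangle^2$.

In the derivation of \eqref{eq:entry}, keep the state $z_l$ fixed and integrate the others. Relax the speed bound to a bound on velocities relative to $v_l$. By Galilean covariance, the resulting integral does not depend on $z_l$. We may therefore average it over $z_l\in\T^3\times B_1$ and apply Lemma~\ref{lem:volume}. Summing the weight over the label $l$ then gives $C\mathsf m_q$. This proves \eqref{eq:pairs}.

By \eqref{eq:gain}, clusters with a third member gain a factor $N^{-c_0/2}$. If there is no third member and the pair is not plain, it was linked during $I_{n-1}$. Integrate over its state at time $u$. The time-reversed auxiliary dynamics then has a link in $[\tau',2\tau]$, so Lemma~\ref{lem:dispersal} gives a factor $N^{-1/5}$.

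For the last assertion, follow the cluster back only to $(n-1)\tau$. Apply Proposition~\ref{prop:marginal} at that time, and Lemma~\ref{lem:girsanov} afterwards. For fixed noises, $\widehat Z_{ij}(u)$ is a measure-preserving function of the two initial states. If there is a third member, use the second version of Lemma~\ref{lem:volume}. If there is none, the path $\widehat Z_{ij}$ has a link in $I_{n-1}$, since it agrees with the true path until the first link. Use Lemma~\ref{lem:dispersal} in reversed time again.
\end{proof}

\section{Propagation of chaos on a fixed time interval}\label{sec:chaos}

We say that an event is \emph{likely} if its complement has probability $O(N^{-c})$.

\subsection{Clusters, particle numbers and energies}

\begin{lemma}\label{lem:clusters}
For suitable $n_1,n_2$ depending only on $s$, it is likely that $T^*>0$ and that the stopping is caused by neither \textup{(S3)} nor \textup{(S4)}. It is also likely that $P_{n\tau}\mu_0\le\frac13\Lambda\omega$ whenever $\tau\le n\tau\le1$.
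\end{lemma}

\begin{proof}
Suppose that a cluster in (S4) has more than $n_1/2$ members at some time before $T^*$. Apply (S4) to its members at the start of its earliest window. We find an earlier window that is not busy, or we reach time zero. This gives a connected admissible family with between $n_1/2$ and $n_1^2$ members. By \eqref{eq:entry}, \eqref{eq:gain} and the second version of Lemma~\ref{lem:volume}, the probability is
\[
\lesssim N\tau^{-1}N^{-c_0(n_1/2-1)/2}.
\]
Choose $n_1$ so that this is at most $N^{-1}$.

Suppose next that such a cluster has at least $n_2/2-1$ busy windows. Fix its at most $n_1$ labels and their exit times, and apply Lemma~\ref{lem:girsanov}. Discard the first window, the last one, and those that begin with an exit. Keep every second one of the remaining busy windows. By Lemma~\ref{lem:dispersal}, each is busy with conditional probability at most $N^{-1/5}$, given the state one window before it starts. The total probability is at most $CN^{n_1}\tau^{-1}N^{-(n_2/2-n_1-3)/10}$. Choose $n_2$ so that this is at most $N^{-1}$.

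Almost surely, two different pairs are never at distance exactly $r$ at the same time. Indeed, at fixed $N$ the law has a bounded density, the positions are $C^1$ in time, and these configurations have codimension two. A new link can therefore only unite two clusters, and a new window adds at most one busy window. The two improved bounds show that (S4) does not cause the stopping.

By Proposition~\ref{prop:marginal} and \eqref{eq:moment}, the number of particles in a given ball of radius $3N^{-1/3}$, at a given time before $T^*$, has $L^k$ norm at most $C\Lambda L^3=C\Lambda^7$. Take $k$ large, and use a union bound over a space-time grid of mesh $N^{-1}$. Since speeds are at most $L$, this treats (S3).

At time zero, (S2)--(S4) follow from \eqref{eq:initial} in the same way, using $Nr^3\le N^{-1/4}$. Finally, \eqref{eq:initial}, \eqref{eq:kernel} and \eqref{eq:moment} bound the $L^k$ norm of $P_{n\tau}\mu_0(z)$ by $C\omega+C\Lambda^3N^{-6c_0}$. A union bound over a grid of polynomial size gives the last claim for $|v|\le2L$. For larger $|v|$, it follows from the Gaussian tail of the kernel.
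\end{proof}

\begin{lemma}\label{lem:energy}
It is likely that the stopping is not caused by \textup{(S2)}.
\end{lemma}

\begin{proof}
We show that $\mathsf m_p\le C_pN+C_p\Lambda L\,\mathsf m_{p-1}$ for integers $p\ge1$. Then $\mathsf m_p\le C_pN(\Lambda L)^p$, so some $e_i$ reaches $L^2$ with probability at most $C_pN\Lambda^{-p}$. It then suffices to take $p$ large.

Apply It\^o's formula to $\sum e_i^p$, using \eqref{eq:energy}. The noise contributes at most $C\mathsf m_{p-1}$. By (S1) and $L\tau\ll\sqrt\tau$, the Coulomb force from distances above $\sqrt\tau$ is at most $C\Lambda$. It contributes at most $C\Lambda L\mathsf m_{p-1}$. The rest of $\Kf$ has $L^1$ norm at most $N^{-1-c}$ and is covered by \eqref{eq:pairs}. Lemma~\ref{lem:pairs} also bounds by $C\mathsf m_{p-1}$ the near-force terms from $I_0$ and from pairs that are not plain. Here the times with $u-n\tau<\tau'$ form a fraction $N^{-c_0}$, so \eqref{eq:pairs} suffices for them.

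It remains to treat plain pairs. A pair is plain on an initial segment of $I_n$. Let $e\ge e'$ be its energies at time $n\tau$. Let $\mathcal I(u)=\int_{n\tau}^u|\Kn(X_{ij})|$, and let $\mathcal I$ be its value at the end of the segment. The near force increases $e_i^p+e_j^p$ by at most $CLe^{p-1}\mathcal I$.

Outside a negligible event, the noise and the far force change this sum by at most $Ce^{p-1}$. So the increase due to the near force is also at most
\[
(e+e'+C)^p-e^p+Ce^{p-1}\le Ce^{p-1}e'.
\]
Altogether it is at most $Ce^{p-1}e'\min\{1,L\mathcal I\}$. The pair starts at distance greater than $r$, and moving from distance $2\varepsilon$ to distance $\varepsilon$ takes a time at least $\varepsilon/(2L)$. Hence
\[
\min\{1,L\mathcal I\}\le CL\int\big(|\Kn|\ind_{|x|\ge\varepsilon}+\varepsilon^{-1}\ind_{|x|\le2\varepsilon}\big)(X_{ij}(u))\,\ind_{\mathcal I(u)\le1}\dd u .
\]
The function in parentheses has integral at most $C\varepsilon^2$.

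As in \eqref{eq:entry}, fix the state of the faster particle at time $n\tau$, and integrate the other against $N\Lambda\omega$. The resulting weight is $e'\omega=\langle v\rangle^{-4}$. While $\mathcal I(u)\le1$, the relative velocity has changed by at most $3$, outside a negligible event. We may thus evaluate the weight using the relative velocity at time $u$. The relative motion preserves volume, so the integral is at most $CN\Lambda L\tau\varepsilon^2=C\Lambda L\tau$. Summing over the faster particle and the windows gives $C\Lambda L\mathsf m_{p-1}$.
\end{proof}

\subsection{Regularity of the mesoscopic density}

\begin{proposition}\label{prop:reg}
It is likely that, for all $t',t\in\tau\mathbb Z$ with $0\le t'\le t\le T^*$,
\begin{equation}\label{eq:reg}
\|P_\tau\mu_t-P_{\tau+t-t'}\mu_{t'}\|_\infty\lesssim\sqrt{t-t'}+N^{-c}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $t',t,z$. Put $d=t+\tau-u\ge\tau$ and $\varphi_u=p_d(\cdot,z)$. By It\^o's formula, the difference in \eqref{eq:reg} at $z$ equals
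\[
\frac1N\sum_i\int_{t'}^t\nabla_v\varphi_u(Z_i)\cdot\Big(\sqrt{2\sigma}\dd B_i+G_i\dd u+\sum_{j\ne i}\Kn(X_{ij})\dd u\Big).
\]
We stop the integrals at $T^*$ and estimate the three terms in $L^k(\Pp)$.

By Proposition~\ref{prop:marginal}, \eqref{eq:moment} and \eqref{eq:kernel}, the norm of $\langle\mu_u,|\nabla_v\varphi_u|\rangle$ is $\lesssim d^{-1/2}$. The quadratic variation of the first term thus has norm $\lesssim N^{-1}\int d^{-7}\dd u\lesssim N^{-6c_0}$, and the Burkholder--Davis--Gundy inequality applies.

For the second term, apply \eqref{eq:moment} at fixed $u$ to the pair terms $N^{-1}|\Kf(X_{ij})||\nabla_v\varphi_u(Z_i)|$. By \eqref{eq:far}, we can take $Y^*\lesssim RN^{-1}d^{-13/2}$. By Proposition~\ref{prop:marginal}, the norm of their sum is $\lesssim d^{-1/2}+Y^*$. The time integral is $\lesssim\sqrt{t-t'}+R\sqrt\tau N^{-6c_0}$.

For the third term, fix a window, on which $d$ varies by at most a factor $2$. Group the particles into the connected components $\alpha$ of the links in this window before $T^*$. Each component has at most $n_1$ members. Let $Y_\alpha$ be the modulus of its contribution. It\^o's formula for each $\varphi_u(Z_i)$ expresses this contribution through endpoint values, the noise and $G_i$. Outside a negligible event, it follows that
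\[
Y_\alpha\lesssim N^{-1}\big(d^{-6}+(\sqrt\tau+R\tau)d^{-13/2}\big)\lesssim N^{-1}d^{-6}.
\]
To estimate the right side of \eqref{eq:moment}, bound $Y_\alpha$ by $N^{-1}\sum_{i,j\in\alpha}\int|\Kn(X_{ij})||\nabla_v\varphi_u(Z_i)|\dd u$. Fix the $k$ integration times. Follow the $l$-th pair, and the particles connected to it, from the start of the window until the $l$-th time. These $k$ groups are disjoint, and none has an outside link while it is followed.

Apply Proposition~\ref{prop:marginal} to all their members at the start of the window. By Lemma~\ref{lem:girsanov}, the groups may then be treated as independent auxiliary systems. Apply Lemma~\ref{lem:volume} with two roots to each of them. Each group contributes a factor $\lesssim\tau d^{-1/2}$. So the norm of $\sum Y_\alpha$ is $\lesssim\tau d^{-1/2}+N^{-1}d^{-6}$. The sum over windows is $\lesssim\sqrt{t-t'}+N^{-6c_0}$.

These bounds are exceeded by a factor $\Lambda$ with probability at most $C\Lambda^{-k}$. Take $k$ large, and use a union bound over $t',t$ and a grid of polynomial size in $\{|v|\le2L\}$. Outside that set, both densities are negligible.
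\end{proof}

\subsection{The collision flux}

Let $t_1\in\tau\mathbb N$ be comparable to a fixed negative power of $\Lambda$, chosen in Section~\ref{sec:end}. The exponents hidden in $\lesssim$ do not depend on this choice. For $t_1\le t\le T^*$, define
\[
\bar t=\tau\lfloor t/\tau\rfloor-t_1,\qquad g(t)=\ind_{|v|\le2L}\,P_{t-\bar t}\,\mu_{\bar t}.
\]
By (S1), $0\le g\le C\Lambda\omega$. The truncation has a negligible effect, and without it $g(t)$ has Lipschitz constant at most $C(\Lambda/t_1)^a$. By Lemma~\ref{lem:Q}, we can write $Q=-\nabla_v\cdot J$. Put
\[
\mathcal J[g]=J(g,g)+E_gg,\qquad J_N(u)=\frac1N\sum_{i\ne j}\K(X_{ij}(u))\,\delta_{Z_i(u)} .
\]
For $u\in I_n$ with $n\ge1$, let $\varrho^{(2)}_u$ be the evolution of $\varrho_n\otimes\varrho_n$ from $n\tau$ to $u$ under the two-particle auxiliary dynamics. Set
\[
\overline J(u,z_1)=N\int\K(x_1-x_2)\ind_{\mathcal D}\,\varrho^{(2)}_u(z_1,z_2)\dd z_2,
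\]
and $\overline J=0$ on $I_0$. Before $T^*$, both $\|\overline J\|_1$ and $\|\mathcal J[g]\|_1$ are $\lesssim1$.

\begin{lemma}\label{lem:flux}
The process
\[
\mathcal R(t)=\int_0^{t\wedge T^*}\Big((J_N-\overline J)\dd u+\frac{\sqrt{2\sigma}}N\sum_i\delta_{Z_i}\dd B_i\Big)
\]
satisfies $\E\sup_{t\le T}\|\mathcal R(t)\|_{H^{-4}}\le N^{-c}$.
\end{lemma}

\begin{proof}
Finite measures on the six-dimensional phase space embed in $H^{-4}$. The stochastic integral therefore contributes $O(N^{-1/2})$. By \eqref{eq:pairs}, the window $I_0$ contributes $\lesssim\tau$.

Define $\widehat J$ like $J_N$, with each pair replaced by $\widehat Z_{ij}$ and with the factor $\ind_{\mathcal D}$ inserted. Plain pairs contribute equally to both. Consider $u\in I_n$ on the event $\{(n-1)\tau<T^*\}$, and condition on $\mathcal F_{(n-1)\tau}$. Under $\E^0$, the pair intensity at time $n\tau$ is $N^2\varrho_n\otimes\varrho_n$, minus diagonal terms bounded by $N\Lambda\|p_\tau\|_\infty$. The auxiliary evolution preserves pointwise bounds. Lemma~\ref{lem:girsanov} gives
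\[
\big\|\E[\widehat J(u)\mid\mathcal F_{(n-1)\tau}]-\overline J(u)\big\|_{\TV}\le N^{-c},\qquad
\E\big[\|\widehat J(u)\|_{\TV}^2\mid\mathcal F_{(n-1)\tau}\big]\lesssim1 .
\]
For the second bound, fix the state and noise of particle $i$. Volume preservation in the relative variables gives $\sum_j\E^0|\K\ind_{\mathcal D}|(\widehat Z_{ij})\lesssim1$. This handles two pairs with at most one common label. For equal pairs, use $|\K|\lesssim N^{1/2}$.

By Lemma~\ref{lem:pairs} and this second moment bound, $\E\int_\tau^T\ind_{u<T^*}\|J_N-\widehat J\|_{\TV}\dd u\le N^{-c}$.

The variables $\ind_{(n-1)\tau<T^*}\int_{I_n}(\widehat J-\overline J)$ are $\mathcal F_{(n+1)\tau}$-measurable. Their second moments are $\lesssim\tau^2$, and their conditional means given $\mathcal F_{(n-1)\tau}$ have norm at most $C\tau N^{-c}$. Apply Doob's inequality in $H^{-4}$ to the even and the odd indices separately. The maximal partial sum has expectation $\lesssim\sqrt\tau+N^{-c}$. By the second moment bound, an incomplete last window contributes $\lesssim\sqrt\tau$.
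\end{proof}

\begin{proposition}\label{prop:consistency}
Define
\[
\widetilde g(t)=P_{t-t_1}f(t_1)-\int_{t_1}^tP_{t-u}\nabla_v\cdot\mathcal J[g(u)]\dd u .
\]
It is likely that $\|g(t)-\widetilde g(t)\|_1\lesssim\sqrt{t_1}$ for all $t\in[t_1,T^*]$.
\end{proposition}

\begin{proof}
Assume \eqref{eq:reg}. We first show that
\begin{equation}\label{eq:Jbar}
\|\overline J(u)-\mathcal J[g(u)]\|_1\lesssim\sqrt{t_1}\qquad\text{for }u\in I_n\cap[t_1,T^*],\quad u-n\tau\ge\tau' .
\end{equation}
The value $\varrho^{(2)}_u(z_1,z_2)$ is the mean of $\varrho_n\otimes\varrho_n$ at the endpoint of the time-reversed auxiliary dynamics started at $(z_1,z_2)$. By \eqref{eq:reg} and the smoothness of $g$, we have $\|\varrho_n-g(u)\|_\infty\lesssim\sqrt{t_1}$. We may therefore replace $\varrho_n$ by $g(u)$.

In the Coulomb part of $\K$, distances below $\sqrt\tau$ contribute $\lesssim\sqrt\tau$. From larger distances, the reversed motion has no link and moves the state by at most $N^{-c}$, outside a negligible event. This part gives $E_gg$ up to $N^{-c}$.

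In the Riesz part, the smooth remainder of $\phi_s$ contributes at most $N^{-c}$. Put $y=(x_1-x_2)/\varepsilon$. Since $N\varepsilon^2=1$, the kernel becomes $K(y)\dd y$ with $K=-\nabla|y|^{-s}$. Let $\rho=N^c$ be as in Lemma~\ref{lem:noisy}. The regions $|y|\ge\rho$ and $|v_1-v_2|\le1/\rho$ contribute $\lesssim\rho^{2-s}+\rho^{-3}$ to either flux. Elsewhere, that lemma shows that the reversed motion ends within $N^{-c}$ of the position $x_1$ and of the incoming velocities. We obtain the integrand in \eqref{eq:J} up to a factor $|K(y)|N^{-c}$. By conservation of energy, that integrand vanishes outside $\mathcal D$. This proves \eqref{eq:Jbar}.

It\^o's formula gives
\[
P_{t-\bar t}\mu_{\bar t}=P_t\mu_0-\int_0^{\bar t}P_{t-u}\nabla_v\cdot\big(\overline J\dd u+\dd\mathcal R\big).
\]
Here $t-u\ge t_1$, and $\mathcal R$ is supported in $\{|v|\le4L\}$. After an integration by parts in time, the term containing $\mathcal R$ has $L^1$ norm at most $C(\Lambda/t_1)^a\sup\|\mathcal R\|_{H^{-4}}$. By Lemma~\ref{lem:flux} and \eqref{eq:initial}, it is likely that this term and $P_t(\mu_0-f_0)$ are $O(N^{-c})$ in $L^1$, uniformly in $t\ge t_1$. Lemma~\ref{lem:Q} gives $\|P_{t_1}f_0-f(t_1)\|_1\le Ct_1$.

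Compare the remaining integrals using \eqref{eq:Jbar} and the last bound in \eqref{eq:kernel}. The times not covered by \eqref{eq:Jbar}, or not common to both integrals, have measure at most $Ct_1$. They contribute $\lesssim\sqrt{t_1}$.
\end{proof}

\subsection{Comparison with the limiting equation}

\begin{proposition}\label{prop:stability}
If $t_1$ is a sufficiently small power of $\Lambda$, then on the event of Proposition~\ref{prop:consistency},
\begin{equation}\label{eq:stability}
\|g(t)-f(t)\|_1\lesssim\sqrt{t_1},\qquad t_1\le t\le T^* .
\end{equation}
\end{proposition}

\begin{proof}
Put $h=\widetilde g-f$ and $\zeta=\ind_{|v|\le2L}$. Let $J^N$ be the flux restricted to impact parameters $|b|\le N$. Then
\[
(\partial_t+v\cdot\nabla_x-\sigma\Delta_v)h+\nabla_v\cdot\big(E_gh+J^N(g,\zeta h)\big)=Q(g-f,f)-E_{g-f}\cdot\nabla_vf-\nabla_v\cdot j,
\]
where
\[
j=E_g(g-\widetilde g)+J\big(g,\zeta(g-\widetilde g)-(1-\zeta)f\big)+(J-J^N)(g,\zeta h).
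\]
By Lemma~\ref{lem:Q} and Proposition~\ref{prop:consistency}, $\|j\|_1\lesssim\sqrt{t_1}$.

Since $g\ge0$, the left side is the forward operator of a Markov process with bounded force and bounded jump rate. Its propagator $\mathcal U(t,u)$ is thus an $L^1$ contraction. The map $h\mapsto E_gh+J^N(g,\zeta h)$ has norm $\lesssim1$ on $L^1$. Duhamel's formula and \eqref{eq:kernel} then give
\[
\|\mathcal U(t,u)\nabla_v\cdot j\|_1\lesssim(t-u)^{-1/2}\|j\|_1
\]
for $t-u\le\Lambda^{-a}$. By contraction, this extends to all $t-u\le T$.

Let $y=\|g-f\|_1$, $Y=\|\langle v\rangle^2(g-f)\|_1$ and $\theta=1-2/s$. Below, $\delta$ denotes a quantity with $\sqrt{t_1}\le\delta\lesssim\sqrt{t_1}$. By \eqref{eq:Qbound} and H\"older's inequality,
\begin{equation}\label{eq:y}
y(t)\le\delta+C\int_{t_1}^ty^{1-\theta}Y^\theta\dd u .
\end{equation}
Since $(f-g)_+\le f\le C_0e^{-a_0|v|^2}$, we also have
\[
Y\le\int|v|^2(g-f)+Cy\log N+N^{-1}.
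\]
In the integral we may replace $g$ by $\widetilde g$ at a cost $\delta$, because both have negligible tails beyond $CL$. Collisions conserve energy, so
\[
\int|v|^2(\widetilde g-f)(t)=2\int_{t_1}^t\!\int v\cdot(E_gg-E_ff)\le C\int_{t_1}^t(1+\|E_{g-f}\|_\infty)Y\dd u .
\]
Interpolation gives $\|E_{g-f}\|_\infty\le C\Lambda y^{1/3}$. As long as $y\le\Lambda^{-3}$, Gronwall's inequality therefore yields $Y(t)\le C\log N\,(\delta+\sup_{u\le t}y(u))$. Inserting this into \eqref{eq:y}, we obtain
\[
y\le2\delta\exp\big(C(\log N)^\theta\big)\le C\Lambda\delta .
\]
The function $\|h\|_1$ is continuous, vanishes at $t_1$, and differs from $y$ by at most $\delta$. For small $t_1$, the condition $y\le\Lambda^{-3}$ therefore persists.
\end{proof}

\subsection{Removal of the stopping}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $t_0\in\tau\mathbb N$, comparable to a negative power of $\Lambda$, so that the right side of \eqref{eq:reg} is at most $L^{-7}$ for $t-t'\le t_0$. Then choose $t_1\le t_0/2$ so that the right side of \eqref{eq:stability} is at most $\Lambda^{-3}t_0^6L^{-7}$. Both powers depend only on $s$, and $\eta$ is fixed afterwards.

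Work on the intersection of the likely events above, and let $t\le T^*$ be a multiple of $\tau$. If $t\ge t_0$, then \eqref{eq:reg}, \eqref{eq:stability} and \eqref{eq:kernel} give
\[
P_\tau\mu_t\le P_{\tau+t_0-t_1}\,g(t-t_0+t_1)+2L^{-7}\le C\omega+CL^{-7}.
\]
If $t<t_0$, use \eqref{eq:reg} with $t'=0$ and the last claim of Lemma~\ref{lem:clusters}. In both cases $P_\tau\mu_t\le\frac12\Lambda\omega$ for $|v|\le2L$. For larger $|v|$ this follows from the speed bound. Thus (S1) does not cause the stopping either. Together with Lemmas~\ref{lem:clusters} and~\ref{lem:energy}, this gives
\[
\Pp(T^*<T)\le CN^{-c}.
\]

Let $|\Psi|\le1$ be a function of $k$ particles, and let $t\ge t_1$. Apply It\^o's formula on $[\bar t,t]$, stopped at $T^*$, to the backward evolution of $\Psi$ under $P^{\otimes k}$. By \eqref{eq:pairs}, the expected modulus of the force on one particle before $T^*$ is $\lesssim1$. With \eqref{eq:kernel}, we get
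\[
\|F_{N,k}(t)-P_{t-\bar t}^{\otimes k}F_{N,k}(\bar t)\|_{\TV}\lesssim k\sqrt{t_1}.
\]
By exchangeability, $F_{N,k}(\bar t)$ is within $k^2/N$ of $\E\mu_{\bar t}^{\otimes k}$. Hence \eqref{eq:stability} gives
\[
\|F_{N,k}(t)-f(t)^{\otimes k}\|_{\TV}\le Ck\Lambda^{-1}+k^2/N,
\]
provided the power defining $t_1$ was taken small enough. This is the claimed bound for $k\le\Lambda$, and for $k>\Lambda$ the claim is trivial. For $t<t_1$, apply It\^o's formula from time zero, and use \eqref{eq:initial} and $\|P_tf_0-f(t)\|_1\le Ct$.
\end{proof}

\section{Two-particle dynamics and the collision operator}\label{sec:two}

Let $K=-\nabla|y|^{-s}$. The relative position of two particles solves $y''=2K(y)$. Consider an orbit with asymptotic speed $U$ and impact parameter $b$, whose minimal distance $y_*$ is reached at time $\theta_*$. Conservation of energy gives $(|y|^2/2)''=|y'|^2+2s|y|^{-s}\ge U^2$. Together with conservation of angular momentum, this yields
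\begin{equation}\label{eq:orbit}
|y(\theta)|^2\ge y_*^2+U^2(\theta-\theta_*)^2,\qquad y_*\ge\max\{|b|,(4/U^2)^{1/s}\}.
\end{equation}
In particular,
\begin{equation}\label{eq:impulse}
\int|K(y(\theta))|\dd\theta\le C\min\{U,\,|b|^{-s}U^{-1}\}.
\end{equation}
For a state $(y,v,v_*)$, let $v^-,v_*^-$ be the incoming velocities. Define
\begin{equation}\label{eq:J}
J(g,h)(v)=\iint K(y)\,g(v_*^-)h(v^-)\dd y\dd v_* ,
\end{equation}
and let $J^B$ be the same integral over the orbits with $|b|\le B$.

\begin{lemma}\label{lem:Q}
We have $Q=-\nabla_v\cdot J$, and $-\nabla_v\cdot J^B$ is the operator $Q$ restricted to $|b|\le B$. With norms taken in $v$,
\[
\|J(g,h)\|_1\le C\iint|v-v_*|^{2-4/s}|g(v_*)||h(v)|,\qquad\|(J-J^B)(g,h)\|_1\le CB^{2-s}\|g\|_1\|h\|_1 .
\]
If $|f|+|\nabla_vf|\le C_0e^{-a_0|v|^2}$, then
\begin{equation}\label{eq:Qbound}
\|Q(h,f)\|_1\le C\|\langle v\rangle^{2-4/s}h\|_1 .
\end{equation}
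\end{lemma}

\begin{proof}
Parametrize states by the incoming velocities, the impact parameter and the time along the orbit. By Liouville's theorem,
\[
\dd y\dd v\dd v_*=U\dd b\dd\theta\dd v^-\dd v_*^- .
\]
Along an orbit, $\int K\cdot\nabla\varphi(v)\dd\theta$ is the total change of $\varphi(v)$. This proves the identities. The two bounds on $J$ follow from \eqref{eq:impulse}.

Fix $v_*$ and put $F(w)=|w|^{1-4/s}f(v_*+w)$. Let $\vartheta(b)$ be the deflection angle at unit speed. By \eqref{eq:impulse}, $\vartheta\le C\min\{1,|b|^{-s}\}$. By scaling,
\[
Q(\delta_{v_*},f)(v_*+\cdot)=\int_{\R^2}(A_{\vartheta(b)}F-F)\dd b .
\]
Here $A_\vartheta$ transports mass from $w$ to the vectors of length $|w|\cos(\vartheta/2)$ at angle $\vartheta/2$ from $w$, with uniform azimuth. It is the composition of a dilation and a spherical mean. Differentiating along dilations and along great circles gives
\[
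\|A_\vartheta F-F\|_1\le C\vartheta\int(|F|+|w||\nabla F|)\dd w\le C\vartheta\langle v_*\rangle^{2-4/s}
\]
for $\vartheta\le\pi/2$. For larger $\vartheta$ this bound is trivial. Integration in $b$ and $v_*$ proves \eqref{eq:Qbound}.
\end{proof}

\begin{lemma}\label{lem:noisy}
Let $\rho=N^c$, with $c>0$ small enough depending on $s$. Take a state in $\mathcal D$ with $|x_1-x_2|\le\rho\varepsilon$ and $|v_1-v_2|\ge1/\rho$. Run the auxiliary dynamics backward for a time in $[\tau',\tau]$. Outside a negligible event, the resulting velocities lie within $1/\rho$ of the incoming velocities of the state $((x_1-x_2)/\varepsilon,v_1,v_2)$.
\end{lemma}

\begin{proof}
Reverse time, and measure space and time in units of $\varepsilon$. The noiseless orbit $y$ has $1/\rho\le U\le CL\le\rho$ and $|\theta_*|\le\rho^2$. For $\theta\le\rho^4$ it stays where the cutoff $\chi$ equals one. Outside a negligible event, the noise $\xi$ added to the relative velocity on this interval is at most $\rho^3\sqrt\varepsilon$.

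Put $\ell^2=(y_*/U)^2+(\theta-\theta_*)^2$. By \eqref{eq:orbit}, $|\nabla K|\le C\ell^{-2}$ within distance $y_*/2$ of $y(\theta)$. Let $q$ be the difference between the noisy and the noiseless orbit, and set $D=|q|/\ell+|q'-\xi|$. As long as $|q|\le y_*/2$, we have $D'\le C(D+|\xi|)/\ell$. Since $\int_0^{\rho^4}\ell^{-1}\le C\log\rho$, it follows that $|q|+|q'|\le\rho^a\sqrt\varepsilon$ on $[0,\rho^4]$. For small $c$, this is at most $\rho^{-3}$.

At $\theta=\rho^4$, we have $|y|\ge U\rho^4/2$, and the radial velocity is at least $U/2$. After that time, both orbits satisfy $|y|\ge U\theta/6$ as long as their velocities have changed by less than $U/6$. During that period the force changes the velocities by at most $CU^{-s-1}\rho^{-4s}\le\rho^{-2}$. The noise changes them by at most $\Lambda\sqrt\tau\le\rho^{-2}$, outside a negligible event. The condition therefore persists. Finally, the center of mass is affected only by the noise.
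\end{proof}

\appendix
\section{Solutions uniform in the noise}\label{app}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
We use the Cauchy--Kovalevskaya method in the form of \cite{Sa}. Let $\|h\|_\lambda$ be the supremum of $e^{\lambda|\operatorname{Re}v|^2}|h|$ over $|\operatorname{Im}x|,|\operatorname{Im}v|<\lambda$. Fix $0<\lambda_0\le\min\{a,1\}/4$, and consider $\lambda\ge\lambda_0/2$. The Gaussian formula for $P_t$ gives
\[
\|P_th\|_\lambda\le\|h\|_{\lambda+t},\qquad0\le\sigma\le1,\quad\lambda+t\le\tfrac12 .
\]

The operator $Q$ commutes with translations in $v$, and so extends to the strip. Given a small $d>0$, factor $e^{-(\lambda+d/2)|\operatorname{Re}v|^2}$ out of both arguments. By Cauchy's estimate, the remaining factors have Lipschitz constants at most $C/d$ times the norms $\|\cdot\|_{\lambda+d}$. The product of the two Gaussians is unchanged by a collision. By \eqref{eq:impulse}, the difference of the gain and loss terms is therefore controlled by
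\[
\int|w|\min\Big\{1,\frac1{d|b|^s|w|}\Big\}\dd b\le Cd^{-2/s}|w|^{1-2/s},\qquad w=v-v_* .
\]
Absorbing $\langle v\rangle^{1-2/s}$ into the weight gives $\|Q(g,h)\|_\lambda\le Cd^{-1/2-1/s}\|g\|_{\lambda+d}\|h\|_{\lambda+d}$. Note that $\frac12+\frac1s<\frac34$.

For $\beta\ge2$, put $d(t,\lambda)=\lambda_0-\lambda-\beta t$ and
\[
\|h\|_*=\sup_{d(t,\lambda)>0}\big(\|h(t)\|_\lambda+d(t,\lambda)^{3/4}\|\nabla_vh(t)\|_\lambda\big).
\]
The bilinear term $\mathcal N(g,h)=Q(g,h)-E_g\cdot\nabla_vh$ satisfies $\|\mathcal N\|_\lambda\le Cd^{-3/4}\|g\|_*\|h\|_*$. By Cauchy's estimate, $\nabla_v\mathcal N$ satisfies the same bound with $d^{-7/4}$. Since $d(u,\lambda+t-u)=d(t,\lambda)+(\beta-1)(t-u)$, we get
\[
\Big\|\int_0^tP_{t-u}\,\mathcal N(g,h)\dd u\Big\|_*\le\frac C\beta\|g\|_*\|h\|_* .
\]
For large $\beta$, the contraction principle gives classical solutions $f^\sigma$ of \eqref{eq:limit} for all $\sigma\in[0,1]$. They lie in a fixed ball of $\|\cdot\|_*$, in which they are unique. On $[0,T]$ with $T=\lambda_0/(4\beta)$, they have unit mass and satisfy the bound of Assumption~\ref{ass}, in modulus, uniformly in $\sigma$.

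To prove positivity, write $Q(f,f)=Q(f_+,f)-Q(f_-,f)$ for $f=f^\sigma$. The operator $Q(f_+,\cdot)$ is a forward Markov generator, so it does not increase $y=\int f_-$. By \eqref{eq:Qbound} and the Gaussian bound, $y'\le Cy\log(2+1/y)$. Since $y(0)=0$, Osgood's lemma gives $y=0$.

The family $f^\sigma$ is equicontinuous and has uniform Gaussian tails. Any limit as $\sigma\to0$ solves the integral equation with $\sigma=0$ in the same ball, and so equals $f^0$. Hence $f^\sigma\to f^0$ in $C([0,T];L^1)$. Apply Theorem~\ref{thm:main} to $f^{\sigma_N}$.
\end{proof}

\end{document}
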